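\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cc}{\mathsf c}
\DeclareMathOperator{\dist}{dist}

\title[Simple spectrum for stationary flows on surfaces]{Simple spectrum for typical minimal stationary incompressible flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral multiplicity of typical minimal area-preserving flows with nondegenerate saddles on closed surfaces of any genus $g\ge2$. First, we prove that almost every such flow has simple spectrum. Second, we prove that, for every nonzero time, the direct sum of all symmetric tensor powers of its Koopman operator has simple spectrum. Hence the convolution powers of the spectral type are mutually singular, and the Cartesian square of the flow has homogeneous spectrum of multiplicity two. Third, both conclusions hold over almost every interval exchange transformation for all roof functions with symmetric logarithmic singularities and piecewise absolutely continuous regular part.

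The proof approximates the flow by long annuli of closed trajectories whose period varies from one trajectory to the next. The resulting shear vanishes on exactly one trajectory, and a suitable function of the Koopman operator concentrates observables near it. An example shows that the exceptional set of flows cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting and motivation}

Let $M$ be a closed connected orientable surface of genus $g\ge2$ with a smooth area form $\omega$. Let $V$ be a smooth time-independent divergence-free vector field on $M$, with flow $\{\Phi_t\}_{t\in\R}$. The $1$-form $\eta=\iota_V\omega$ is closed, so the flow is locally Hamiltonian. The transport equation
\[
\partial_t\theta+V\cdot\nabla\theta=0,\qquad \theta|_{t=0}=\theta_0,
\]
is solved by $\theta(t)=U_{-t}\theta_0$, where $U_tF:=F\circ\Phi_t$ is the Koopman group.

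Up to unitary equivalence, this group is determined by two invariants. One is the \emph{maximal spectral type} $\sigma$ on the space $L^2_0(M)$ of mean-zero functions, which records the frequencies present in solutions. The other is the \emph{multiplicity function}, which counts the independent modes at each frequency. The spectrum is \emph{simple} if the multiplicity is one. Equivalently, there is a single solution whose values $\theta(t)$, $t\in\R$, span a dense subspace of $L^2(M)$.

For typical minimal flows with nondegenerate saddles, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} recently proved that $\sigma$ is singular. They describe the multiplicity problem for these flows as completely open, and likewise for the model of special flows over rotations with logarithmic singularities; see \cite[Section~1]{FKU} and also \cite{KL}. Our aim is to solve this problem for typical minimal flows.

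The starting point is the mechanism studied by Hu, Li and Zhang \cite{HLZ} in planar regions of closed trajectories. Variation of the period across trajectories produces shear, which gives decay at the rate $t^{-1}$ \cite[Theorem~1.2]{HLZ}. A trajectory at which the period has a nondegenerate critical point gives the larger contribution $t^{-1/2}$ \cite[Example~8.1]{HLZ}. Minimal flows have no closed trajectories, but we shall see that they are well approximated by annuli with exactly one such shearless trajectory. Since this one trajectory dominates all the others, there is room for only one mode at each frequency.

\medskip
\noindent\textbf{Notation.}
We write $\{x\}$ for the fractional part of $x$ and $|E|$ for the Lebesgue measure of a set $E$. An arc is an interval in $[0,1)$ regarded as the circle $\R/\Z$. Unlabelled norms of functions are $L^2$ norms. For a map $T$, the Birkhoff sums are $S_jf:=\sum_{0\le i<j}f\circ T^i$ and $S_{-j}f:=-(S_jf)\circ T^{-j}$, for $j\ge0$. The cyclic subspace of $F$ is the closed linear span of $\{U_tF\}_{t\in\R}$. Its spectral measure $\sigma_F$ is defined by $\langle U_tF,F\rangle=\int e^{it\xi}\,d\sigma_F(\xi)$. The symbol $\odot$ denotes the symmetric tensor product.

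\subsection{Main results}

We impose two assumptions on the velocity field:
\begin{itemize}
\item[\textbf{(A1)}] Every zero of $V$ is a nondegenerate saddle.
\item[\textbf{(A2)}] No nonconstant trajectory joins two saddles, or a saddle to itself.
\end{itemize}
The flow is then minimal, in the sense that every nonconstant trajectory is dense. The set $\Sigma$ of saddles has $2g-2$ points. The integrals of $\eta$ over a basis of $H_1(M,\Sigma;\Z)$ form a vector in $\R^{4g-3}$. A property holds for \emph{almost every} $V$ if it holds whenever this vector lies outside a fixed Lebesgue null set. This is the notion of typical flow used in \cite{U11,FKU}. In the class considered there, defined by (A1) and the absence of saddle loops homologous to zero, (A2) holds for almost every $V$.

Our first result gives the multiplicity.

\begin{theorem}\label{thm:simple}
For every $g\ge2$ and almost every $V$ satisfying (A1)--(A2), the flow $\{\Phi_t\}$ has simple spectrum.
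\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The exceptional set is described by the integrals of $\eta$ alone. Thus the conclusion holds simultaneously for all smooth time changes of a typical flow.
\item[(ii)] The words ``almost every'' cannot be replaced by ``every''; see Example~\ref{ex:cover}.
\end{itemize}
\end{remark}

The second result is stronger. It concerns each time-$t$ map and any finite number of particles.

\begin{theorem}\label{thm:fock}
For every $g\ge2$ and almost every $V$ satisfying (A1)--(A2), the following holds. For every $t\ne0$, the operator
\[
\bigoplus_{r\ge1}U_t^{\odot r}\quad\text{on}\quad\bigoplus_{r\ge1}L_0^2(M)^{\odot r}
\]
has simple spectrum. In particular, the measures $\sigma,\ \sigma*\sigma,\ \sigma*\sigma*\sigma,\dots$ are mutually singular.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The theorem determines the multiplicities of all Cartesian powers of the flow; see Corollary~\ref{cor:powers}.
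\item[(ii)] It applies to real-analytic flows. One may take for $\eta$ the real part of a typical holomorphic $1$-form with simple zeros, and for $\omega$ the hyperbolic area form.
\end{itemize}
\end{remark}

Both theorems are proved through a cross-section. Fix an irreducible permutation $\pi$ of $d\ge2$ letters and a positive probability vector $\lambda\in\R^d$. Let $T=T_{\pi,\lambda}$ be the corresponding interval exchange transformation of $[0,1)$, and let $0=\beta_0<\dots<\beta_d=1$ be the endpoints of the exchanged intervals. We consider roof functions of the following type:
\begin{itemize}
\item[\textbf{(B)}] We have $\inf f>0$ and
\begin{equation}\label{eq:roof}
f(x)=-\sum_{a=0}^{d-1}\Big(C_a^+\log\{x-\beta_a\}+C_a^-\log\{\beta_a-x\}\Big)+f_{\rm reg}(x).
\end{equation}
Here $C_a^\pm\ge0$, $\sum_aC_a^+=\sum_aC_a^-=:\cc>0$, and the restriction of $f_{\rm reg}$ to each $(\beta_a,\beta_{a+1})$ is absolutely continuous up to the endpoints.
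\end{itemize}
The special flow over $T$ under $f$ acts on $X:=\{(x,s):0\le s<f(x)\}$ with the measure $dx\,ds$. It moves points upwards at unit speed, with $(x,f(x))$ identified with $(Tx,0)$. We keep the notation $\Phi_t$, $U_t$, $\sigma$ for this flow.

\begin{theorem}\label{thm:special}
For every irreducible $\pi$ and Lebesgue almost every $\lambda$, the conclusions of Theorems~\ref{thm:simple} and~\ref{thm:fock} hold for the special flow over $T_{\pi,\lambda}$ under every roof satisfying (B).
\end{theorem}

\subsection{Novelties and methods}

The main new points are the following.
\begin{itemize}
\item[(a1)] We give a criterion for simple spectrum based on the variation of the period (Theorem~\ref{thm:criterion}). The classical rank-one argument needs towers whose return time is almost constant. Our criterion applies when the return time has a strictly convex profile with an interior minimum.
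\item[(a2)] We construct towers along which this profile converges to $-\cc\log(2\sin\pi z)$ plus an affine function (Proposition~\ref{prop:profile}). The formula is the same in every genus.
\item[(a3)] The corresponding weak limits of the Koopman operators are explicit quotients of Gamma functions, and they separate finite sets of frequencies (Lemma~\ref{lem:gamma}).
\end{itemize}
The methods are as follows.
\begin{itemize}
\item[(b1)] A thin tube around one trajectory of an approximating annulus carries, up to a small error, a single cyclic subspace. This alone says little, since the tube has small measure. Let $t_n$ be the least period in the annulus, and keep only the frequencies $\xi$ with $t_n\xi$ within $\delta$ of $2\pi\Z$. The sheared trajectories contribute mass $O(\delta)$ to this part of the spectrum. The tube around the shearless trajectory contributes mass of order $\sqrt\delta$. So the filter confines an observable to the tube while commuting with the flow, and this excludes multiplicity two.
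\item[(b2)] The towers come from Rauzy--Veech induction. The cancellation between the two sides of the singularities is due to Ulcigrai \cite{U11}. The idea of combining it with the rigidity towers of Veech \cite{V84} is due to \cite{FKU}. We need partial sums and the exact limit profile, so we include a proof.
\end{itemize}

\subsection{Related works}

\textit{(A) Period variation.}
The paper \cite{HLZ} derives sharp mixing and stretching rates from the variation of the period. It does not consider minimal flows or spectral multiplicity. The inverse square root singularity that a critical point of a frequency produces in a spectral density is known in physics as a van Hove singularity \cite{VH}.

\textit{(B) Spectral type of surface flows.}
Typical flows satisfying (A1)--(A2) are weakly mixing \cite{U09} and not mixing \cite{U11}. Singularity of the spectrum was proved in \cite{FL} for a symmetric logarithmic roof over typical rotations, in \cite{CFKU} for genus two with isomorphic saddles, and in \cite{FKU} for every genus. Disjointness of rescalings is studied in \cite{BU}. These works do not determine the multiplicity. For flows on the torus with a sufficiently degenerate rest point, Fayad, Forni and Kanigowski \cite{FFK} proved that the spectrum is typically Lebesgue with infinite multiplicity. Theorem~\ref{thm:simple} places the flows considered here at the opposite extreme.

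\textit{(C) Multiplicity.}
Bounding the multiplicity by approximation with cyclic subspaces goes back to Katok and Stepin \cite{KS} and Chacon \cite{Ch}. Veech \cite{V84} proved that typical interval exchanges have rank one, and hence simple spectrum. Weak limits of powers were used by Ageev \cite{Ag} and Ryzhikov \cite{R99} to obtain homogeneous spectrum of multiplicity two. They were used by Ryzhikov \cite{R07} and by Lema\'nczyk and Parreau \cite{LP} to obtain simple spectrum of symmetric powers. Section~\ref{sec:fock} follows that strategy. Smooth examples with homogeneous spectrum were constructed by the Anosov--Katok method in \cite{Ku}.

\subsection{Organization}

Section~\ref{sec:towers} finds the period profile, and Section~\ref{sec:koopman} computes the limits of the Koopman operators. Sections~\ref{sec:simple} and~\ref{sec:fock} prove Theorems~\ref{thm:simple} and~\ref{thm:fock}, each together with the corresponding part of Theorem~\ref{thm:special}. Section~\ref{sec:examples} gives examples, Section~\ref{sec:powers} treats Cartesian powers, and Section~\ref{sec:conclusion} concludes. The Appendix contains the construction of the towers and the reduction to special flows.

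\section{Towers and their periods}\label{sec:towers}

A \emph{tower} of height $q$ over an interval $J$ is a family of pairwise disjoint intervals $T^iJ$, $0\le i<q$, each contained in one of the exchanged intervals. These intervals are its \emph{floors}. We consider a sequence of towers of heights $q_n$ over $J_n=[x_n,x_n+\ell_n)$, and write $\cT_n$ for the union of the floors. The transverse coordinate and the travel times are
\[
Z_n\big(T^i(x_n+\ell_nz)\big):=z\quad(0\le i<q_n),\qquad
\tau_{n,j}(z):=S_jf(x_n+\ell_nz)\quad(0\le j\le q_n),
\]
for $0<z<1$. We also regard $Z_n$ as a function of $(x,s)\in X$. For any function $v$, we set $v(Z_n):=0$ when $x\notin\cT_n$.

\begin{definition}\label{def:profile}
The towers have \emph{period profile} $h:(0,1)\to\R$ if the following hold.
\begin{itemize}
\item[(T1)] We have $\ell_n\to0$ and $q_n\ell_n\to1$, and $T^{q_n}$ translates $J_n$ by $\delta_n=o(\ell_n)$.
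\item[(T2)] The family $\{\tau_{n,j}:n\ge1,\ 0\le j\le q_n\}$ is uniformly equicontinuous on each compact subset of $(0,1)$.
\item[(T3)] There are numbers $t_n$ such that $\tau_{n,q_n}-t_n\to h$ locally uniformly on $(0,1)$.
\end{itemize}
\end{definition}

Thus most of $X$ resembles an annulus in which the trajectory with label $z$ has period $t_n+h(z)$. The main result of this section identifies $h$.

\begin{proposition}\label{prop:profile}
For every irreducible $\pi$ and almost every $\lambda$, there is a sequence of towers which, for every $f$ satisfying (B), has the period profile
\begin{equation}\label{eq:profile}
h(z)=-\cc\log(2\sin\pi z)+b\Big(z-\frac12\Big),\qquad b:=\int_0^1f_{\rm reg}'(x)\,dx.
\end{equation}
\end{proposition}

The proof uses two lemmas. The first concerns only the map $T$ and is proved in Appendix~\ref{app:towers}.

\begin{lemma}\label{lem:towers}
For every irreducible $\pi$ and almost every $\lambda$, there are $C>0$, $\gamma\in(0,1)$ and towers satisfying (T1) with the following properties.
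\begin{itemize}
\item[(i)] For all $n$, all $x\in J_n$, all $0\le j\le q_n$ and every arc $K$,
\[
\Big|\#\{0\le i<j:T^ix\in K\}-j|K|\Big|\le C\big(1+|K|/\ell_n\big)^{1-\gamma}.
\]
\item[(ii)] Uniformly over arcs $K$ of length $\ell_n$, we have $|K\setminus\cT_n|=o(\ell_n)$.
\end{itemize}
\end{lemma}

The second says that a fixed function is spread evenly across the annuli.

\begin{lemma}\label{lem:indep}
Assume (T1). For every bounded Borel function $v$ on $(0,1)$ and every $G\in L^1(0,1)$,
\[
\int v(Z_n)\,G\longrightarrow\int_0^1v(z)\,dz\int G.
\]
The same holds for $G\in L^1(X)$, with integrals over $X$.
\end{lemma}

\begin{proof}
Integration in $s$ reduces the second statement to the first. By density, we may assume that $G$ is continuous on $[0,1]$. On each floor $P$ we then have $\int_Pv(Z_n)G=\int_0^1v\,dz\int_PG+o(\ell_n)$, uniformly in $P$. Summing over the floors and using $|\cT_n|\to1$ gives the claim.
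\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Take the towers of Lemma~\ref{lem:towers}, and write $f=f_{\log}+f_{\rm reg}$ as in \eqref{eq:roof}.

\medskip\noindent\textit{Step 1. The regular part.}
Let $z<z'$. The difference
\[
S_jf_{\rm reg}(x_n+\ell_nz')-S_jf_{\rm reg}(x_n+\ell_nz)
\]
is the integral of $f'_{\rm reg}$ over a union of $j$ disjoint intervals of total length at most $z'-z$. Since $f'_{\rm reg}\in L^1$, these sums are uniformly equicontinuous. For $j=q_n$, the difference tends to $b(z'-z)$ by Lemma~\ref{lem:indep}. Equicontinuity makes this convergence uniform.

\medskip\noindent\textit{Step 2. Cancellation in the logarithmic part.}
Let $x=x_n+\ell_nz$ and $j\le q_n$. For $0\le i<j$, set
\[
u^+_{a,i}:=\{T^ix-\beta_a\}/\ell_n,\qquad u^-_{a,i}:=\{\beta_a-T^ix\}/\ell_n.
\]
Then
\[
\frac{d}{dz}S_jf_{\log}(x)=\sum_a\sum_{i<j}\Big(\frac{C_a^-}{u^-_{a,i}}-\frac{C_a^+}{u^+_{a,i}}\Big).
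\]
By Lemma~\ref{lem:towers}(i), the number of $i$ with $u^\pm_{a,i}\le u$ is $j\ell_nu+O(u^{1-\gamma})$ for $1\le u\le1/\ell_n$. Integration by parts gives, for $1\le R\le1/\ell_n$,
\[
\sum_{i:\,u^\pm_{a,i}>R}\frac1{u^\pm_{a,i}}=j\ell_n\log\frac1{\ell_nR}+O(R^{-\gamma}).
\]
The main term does not depend on $a$ or on the sign. Since $\sum_aC_a^+=\sum_aC_a^-$, it cancels:
\begin{equation}\label{eq:cancel}
\frac{d}{dz}S_jf_{\log}(x)=\sum_a\bigg(\sum_{i:\,u^-_{a,i}\le R}\frac{C_a^-}{u^-_{a,i}}-\sum_{i:\,u^+_{a,i}\le R}\frac{C_a^+}{u^+_{a,i}}\bigg)+O(R^{-\gamma}).
\end{equation}
No $\beta_a$ lies in the interior of a floor. Hence $u^+_{a,i}\ge z$ and $u^-_{a,i}\ge1-z$. For $R=1$, each inner sum has at most one term, so \eqref{eq:cancel} is bounded in absolute value by $C/(z(1-z))$. Together with Step~1, this proves (T2).

\medskip\noindent\textit{Step 3. The limit.}
Take $j=q_n$ and fix an integer $R$. By Lemma~\ref{lem:towers}(ii), the gaps between floors within distance $(R+1)\ell_n$ of $\beta_a$ have total length $o(\ell_n)$. Therefore, locally uniformly in $z$, the numbers $u^+_{a,i}\le R$ are $k+z+o(1)$ with $0\le k<R$. Likewise, the numbers $u^-_{a,i}\le R$ are $k+1-z+o(1)$. Let $n\to\infty$ and then $R\to\infty$ in \eqref{eq:cancel}. We obtain, locally uniformly,
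\[
\frac{d}{dz}S_{q_n}f_{\log}(x_n+\ell_nz)\longrightarrow\cc\sum_{k\ge0}\Big(\frac1{k+1-z}-\frac1{k+z}\Big)=-\cc\,\pi\cot\pi z.
\]
With Step~1, this proves (T3) for $t_n:=\tau_{n,q_n}(1/2)-h(1/2)$.
\end{proof}

\section{Koopman operators at the period times}\label{sec:koopman}

In this section, $f$ is any integrable roof with $\inf f>0$ that is continuous on each $(\beta_a,\beta_{a+1})$. We assume that the towers have a period profile $h$.

To keep track of the transverse coordinate, we use a version of strong two-scale convergence \cite{Al}. Let $\mathcal K:=L^2((0,1);L^2(X))$. Call $\Psi\in\mathcal K$ \emph{elementary} if it is a finite sum $\sum_kv_k\otimes G_k$, with $v_k$ bounded and $G_k\in L^2(X)$. For such $\Psi$, set $\iota_n\Psi:=\sum_kv_k(Z_n)G_k$. Lemma~\ref{lem:indep} gives
\begin{equation}\label{eq:isometry}
\langle\iota_n\Psi,\iota_n\Psi'\rangle\longrightarrow\langle\Psi,\Psi'\rangle_{\mathcal K}\quad\text{for elementary }\Psi,\Psi'.
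\end{equation}
For $F_n\in L^2(X)$ and $\Psi\in\mathcal K$, we write $F_n\rightsquigarrow\Psi$ if, for every $\varepsilon>0$, some elementary $\Psi'$ satisfies
\[
\|\Psi-\Psi'\|_{\mathcal K}<\varepsilon\quad\text{and}\quad\limsup_n\|F_n-\iota_n\Psi'\|<\varepsilon.
\]
This relation is linear. By \eqref{eq:isometry}, it implies
\begin{equation}\label{eq:twoscale}
\lim_n\|F_n-\iota_n\Psi'\|=\|\Psi-\Psi'\|_{\mathcal K}\quad\text{for every elementary }\Psi'.
\end{equation}
It also implies that $F_n$ converges weakly to $\int_0^1\Psi(z)\,dz$.

\begin{proposition}\label{prop:limit}
Let $F\in L^2(X)$, and let $\psi$ be a continuous function on the unit circle. Then
\[
\psi(U_{t_n})F\rightsquigarrow\Psi,\qquad\text{where }\Psi(z):=\psi(U_{-h(z)})F.
\]
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the space of continuous functions on $\R^2$ with compact support in the open set
\[
\{(x,s):x\in(0,1)\setminus\{\beta_1,\dots,\beta_{d-1}\},\ 0<s<f(x)\}.
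\]
It is dense in $L^2(X)$. Both $\psi(U_{t_n})F$ and $\Psi$ have norm at most $\|\psi\|_\infty\|F\|$. By linearity and density, we may thus assume that $F\in\mathcal C$ and $\psi(w)=w^m$ with $m\in\Z$.

Fix a compact interval $K\subset(0,1)$, and let $x=T^i(x_n+\ell_nz)$ with $z\in K$ and $0\le i<q_n$. For large $n$, we have $T^{q_n}x=x+\delta_n$ and
\[
S_{q_n}f(x)=\tau_{n,q_n}(z)-\tau_{n,i}(z)+\tau_{n,i}(z+\delta_n/\ell_n)=t_n+h(z)+o(1),
\]
by (T1)--(T3). Iterating $|m|$ times on a slightly larger interval gives
\begin{equation}\label{eq:return}
T^{mq_n}x=x+m\delta_n,\qquad S_{mq_n}f(x)=mt_n+mh(Z_n(x))+o(1),
\end{equation}
uniformly on $\{Z_n\in K\}$.

Set $\widetilde F(x,t):=F(\Phi_t(x,0))=\sum_{j\in\Z}F(T^jx,t-S_jf(x))$. This function is bounded. For bounded $t$ only finitely many $j$ contribute, so $\widetilde F$ is continuous there outside finitely many vertical lines. Since $\widetilde F(x,t)=\widetilde F(T^jx,t-S_jf(x))$, formula \eqref{eq:return} gives
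\begin{equation}\label{eq:Um}
U_{mt_n}F(x,s)=\widetilde F\big(x+m\delta_n,\ s-mh(Z_n(x))+o(1)\big)\quad\text{on }\{Z_n\in K\}.
\end{equation}
Let $\tilde h$ be a step function on $K$, and put $\Psi'(z):=\mathbf 1_K(z)U_{-m\tilde h(z)}F$. This is elementary, and $\iota_n\Psi'(x,s)=\widetilde F(x,s-m\tilde h(Z_n(x)))$ on $\{Z_n\in K\}$.

Given $\varepsilon>0$, choose $K$ with $|K|>1-\varepsilon$. Next choose $X'\subset X$ with $|X\setminus X'|<\varepsilon$, on which $s$ is bounded and $x$ stays away from the relevant vertical lines. Finally choose $\tilde h$ uniformly close to $h$ on $K$. By \eqref{eq:Um} and uniform continuity, $|U_{mt_n}F-\iota_n\Psi'|\le\varepsilon$ on $X'\cap\{Z_n\in K\}$ for large $n$. The complement of this set has measure $O(\varepsilon)$ for large $n$, by Lemma~\ref{lem:indep}. Hence
\[
\limsup_n\|U_{mt_n}F-\iota_n\Psi'\|^2=O(\varepsilon).
\]
Strong continuity of $U_t$ gives $\|\Psi-\Psi'\|_{\mathcal K}^2=O(\varepsilon)$ as well. The implied constants depend only on $F$ and $|X|$, so the proposition follows.
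\end{proof}

\section{Proof of Theorem \ref{thm:simple}}\label{sec:simple}

The main result of this section is the following criterion.

\begin{theorem}\label{thm:criterion}
Let $T$ be an ergodic interval exchange, and let $f$ be as in Section~\ref{sec:koopman}. Suppose that some sequence of towers has a period profile $h\in C^2(0,1)$ with $h''>0$, and that $h'(z_0)=0$ for some $z_0\in(0,1)$. Then the special flow has simple spectrum.
\end{theorem}

Adding a constant to $t_n$, we may assume that $h(z_0)=0$, so that $h\ge0$. The proof needs three lemmas. For $0<\delta<1$, define the filter
\[
\psi_\delta(e^{iu}):=\sum_{k\in\Z}\Big(1-\frac{|u-2\pi k|}\delta\Big)_+.
\]
The first lemma compares the sheared trajectories with the shearless one.

\begin{lemma}\label{lem:filter}
Let $\xi_0\ne0$ and $v_\delta(z):=(1-|\xi_0|h(z)/\delta)_+$. There are $\kappa,\delta_0>0$ such that
\[
\|\psi_\delta(e^{-i\xi h})-v_\delta\|_{L^2(0,1)}\le\tfrac1{10}\|v_\delta\|_{L^2(0,1)}
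\]
whenever $0<\delta<\delta_0$ and $|\xi-\xi_0|\le\kappa|\xi_0|$. The support of $v_\delta$ shrinks to $z_0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
For small $u>0$, the set $\{h\le u\}$ is an interval around $z_0$ of length comparable to $\sqrt u$. This gives the last assertion, and shows that $\|v_\delta\|^2$ is comparable to $\sqrt\delta$.

Let $\kappa\le1/2$. Since $h\ge0$, we can write
\[
\psi_\delta(e^{-i\xi h})=\big(1-|\xi|h/\delta\big)_++w.
\]
Here $0\le w\le1$, and $w$ vanishes unless $|\xi|h\in[2\pi k-\delta,2\pi k+\delta]$ for some $k\ge1$.

The first term differs from $v_\delta$ by at most $2\kappa$, and only on $\{h\le2\delta/|\xi_0|\}$. So the difference has norm at most $C\kappa\|v_\delta\|$, with $C$ independent of $\kappa$ and of small $\delta$.

We turn to $w$. The shear $|h'|$ increases with the distance from $z_0$ on both sides. Hence the distribution of $|\xi|h$ has a nonincreasing density on $(0,\infty)$. The mass of $[2\pi k-\delta,2\pi k+\delta]$ is therefore at most $2\delta/\pi$ times the mass of $[2\pi k-\delta-\pi,2\pi k-\delta]$. The latter intervals are disjoint, so $\|w\|^2\le\delta=o(\|v_\delta\|^2)$. It remains to choose $\kappa$ and $\delta_0$ small.
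\end{proof}

The second lemma says that a thin tube carries approximately one cyclic subspace.

\begin{lemma}\label{lem:tube}
Let $F_1,F_2\in L^2(X)$ and $\varepsilon>0$. There is $\varrho>0$ with the following property. For every bounded $v$ supported in $[z_0-\varrho,z_0+\varrho]$, there are cyclic subspaces $\cZ_n$ such that
\[
\limsup_n\dist\big(v(Z_n)F_j,\cZ_n\big)\le\varepsilon\|v\|,\qquad j=1,2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:isometry}, we have $\|v(Z_n)G\|\to\|v\|\|G\|$ for every $G\in L^2(X)$. We may therefore assume that $F_1,F_2\in\mathcal C$. Choose $c,R>0$ such that both functions vanish unless $0<s<\min\{R,f(x)-c\}$.

Parametrize the part of $X$ above $\cT_n$ by
\[
(z,t)\longmapsto\Phi_t(x_n+\ell_nz,0),\qquad0\le t<\tau_{n,q_n}(z).
\]
The measure becomes $\ell_n\,dz\,dt$, and $v(Z_n)F_j$ becomes $v(z)G_j(z,t)$, where
\[
G_j(z,t):=\sum_{0\le i<q_n}F_j\big(T^i(x_n+\ell_nz),\ t-\tau_{n,i}(z)\big).
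\]
Let $\varepsilon'>0$. By (T2), we can choose $\varrho$ so that two statements hold for $|z-z_0|\le\varrho$ and large $n$. First, each term of $G_j(z,t)$ differs from the same term of $G_j(z_0,t)$ by at most $\varepsilon'$. Second,
\[
\tau_{n,q_n}(z)>L_n:=\tau_{n,q_n}(z_0)-c.
\]
Each of these $q_n$ differences vanishes outside a set of times of measure at most $2R$. At any given time, at most two of them are nonzero. Since $q_n\ell_n\le1$, we get
\[
\ell_n\iint|v(z)|^2\,|G_j(z,t)-G_j(z_0,t)|^2\,dt\,dz\le4R\,\varepsilon'^2\|v\|^2.
\]
Take $\varepsilon'$ with $4R\varepsilon'^2\le\varepsilon^2/4$.

The functions $G_j(z_0,\cdot)$ are supported in $[0,L_n]$. For fixed $n$, they can be approximated arbitrarily well in $L^2$ by step functions on the grid of mesh $L_n/N$, with $N$ large. For $0\le k<N$, the function $v(z)\mathbf 1_{[kL_n/N,(k+1)L_n/N)}(t)$ is the image of $v(z)\mathbf 1_{[0,L_n/N)}(t)$ under $U_{-kL_n/N}$. The cyclic subspace $\cZ_n$ of this last function has the required property when $N=N(n)$ is large enough.
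\end{proof}

The third lemma is classical; compare \cite{Ch}.

\begin{lemma}\label{lem:chacon}
Suppose that $F_1,F_2$ have equal spectral measures and orthogonal cyclic subspaces. Then every cyclic subspace $\cZ$ satisfies
\[
\dist(F_1,\cZ)^2+\dist(F_2,\cZ)^2\ge\|F_1\|^2.
\]
\end{lemma}

\begin{proof}
Write $L^2(X)$ as a direct integral in which $U_t$ is multiplication by $e^{it\xi}$. For almost every $\xi$, the vectors $F_1(\xi)$ and $F_2(\xi)$ are orthogonal and have equal norms. The fibre of $\cZ$ has dimension at most one. By Bessel's inequality, the squared norms of the projections of these two vectors onto that fibre add up to at most $\|F_1(\xi)\|^2$. Integration in $\xi$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that the spectrum is not simple. By ergodicity, the eigenvalue $0$ is simple. So there is $\xi_0\ne0$ such that, in every neighborhood of $\xi_0$, the multiplicity is at least two on a set of positive $\sigma$-measure.

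Let $\kappa,\delta_0$ be given by Lemma~\ref{lem:filter}. Choose unit vectors $F_1,F_2$ with orthogonal cyclic subspaces and a common spectral measure $\sigma_0$ supported in $\{|\xi-\xi_0|\le\kappa|\xi_0|\}$. Let $\varrho$ be given by Lemma~\ref{lem:tube} with $\varepsilon=1/10$. Then fix $\delta<\delta_0$ so small that $v:=v_\delta$ is supported in $[z_0-\varrho,z_0+\varrho]$.

Set $F_{j,n}:=\psi_\delta(U_{t_n})F_j$. By Proposition~\ref{prop:limit}, \eqref{eq:twoscale} and Lemma~\ref{lem:filter},
\[
\lim_n\|F_{j,n}-v(Z_n)F_j\|^2=\int\!\!\int_0^1\big|\psi_\delta(e^{-i\xi h(z)})-v(z)\big|^2dz\,d\sigma_0(\xi)\le\frac{\|v\|^2}{100}.
\]
With the subspaces $\cZ_n$ of Lemma~\ref{lem:tube}, it follows that
\[
\liminf_n\|F_{1,n}\|\ge\tfrac9{10}\|v\|,\qquad\limsup_n\dist(F_{j,n},\cZ_n)\le\tfrac15\|v\|\quad(j=1,2).
\]
On the other hand, $F_{j,n}$ lies in the cyclic subspace of $F_j$. Its spectral measure is $|\psi_\delta(e^{it_n\xi})|^2\,d\sigma_0(\xi)$, which does not depend on $j$. Lemma~\ref{lem:chacon} thus applies to $F_{1,n},F_{2,n}$ and gives $2/25\ge81/100$. This contradiction proves the theorem.
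\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple} and of the first part of Theorem~\ref{thm:special}]
For almost every $\lambda$, the map $T$ is ergodic \cite{Ma,V82} and Proposition~\ref{prop:profile} applies. The profile \eqref{eq:profile} satisfies $h''(z)=\cc\pi^2/\sin^2\pi z>0$ and tends to $+\infty$ at both endpoints. So Theorem~\ref{thm:criterion} gives simple spectrum for every roof satisfying (B). Lemma~\ref{lem:reduction} transfers the conclusion to almost every $V$.
\end{proof}

\section{Proof of Theorem \ref{thm:fock}}\label{sec:fock}

Let $h$ be given by \eqref{eq:profile}. Define
\[
p(\xi):=\int_0^1e^{i\xi h(z)}\,dz\quad(\xi\in\R),\qquad\zeta:=\frac\cc2+\frac{ib}{2\pi}.
\]
Cauchy's beta integral \cite[(5.12.5)]{NIST} states that
\[
\frac1\pi\int_{-\pi/2}^{\pi/2}(2\cos u)^se^{iwu}\,du=\frac{\Gamma(1+s)}{\Gamma(1+\frac{s+w}2)\,\Gamma(1+\frac{s-w}2)},\qquad\operatorname{Re}s>-1.
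\]
With $u=\pi(z-1/2)$, $s=-i\cc\xi$ and $w=b\xi/\pi$, it gives
\begin{equation}\label{eq:gamma}
p(\xi)=\frac{\Gamma(1-i\cc\xi)}{\Gamma(1-i\zeta\xi)\,\Gamma(1-i\bar\zeta\xi)}.
\end{equation}
Call $(\xi_1,\dots,\xi_r)\in\R^r$ \emph{generic} if the numbers $|\xi_j|$ are nonzero and distinct.

\begin{lemma}\label{lem:gamma}
Let $(\xi_1,\dots,\xi_r)$ and $(\xi'_1,\dots,\xi'_{r'})$ be generic, and let $\alpha\in\R$. Suppose that
\begin{equation}\label{eq:products}
\prod_{j=1}^rp(m\xi_j)=e^{im\alpha}\prod_{j=1}^{r'}p(m\xi'_j)\quad\text{for all integers }m\ge1.
\end{equation}
Then $r=r'$, and the two tuples differ by a permutation.
\end{lemma}

\begin{proof}
The numbers $i\cc$, $i\zeta$ and $i\bar\zeta$ are not real, so Stirling's series applies to each factor in \eqref{eq:gamma}. Since $\zeta+\bar\zeta=\cc$, we obtain, for every $N$ and as $\xi\to\pm\infty$,
\[
p(\xi)=a_\pm|\xi|^{-1/2}e^{ih_*\xi}\exp\Big(\sum_{k\le N,\ k\text{ odd}}c_k\xi^{-k}+O(|\xi|^{-N-1})\Big).
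\]
Here $a_\pm\ne0$, $h_*=-2\operatorname{Re}\big(\zeta\log(\cc/\zeta)\big)$, and
\[
c_k=\frac{i^kB_{k+1}}{k(k+1)}\big(\cc^{-k}-\zeta^{-k}-\bar\zeta^{-k}\big).
\]
The Bernoulli numbers $B_{k+1}$ are nonzero for odd $k$.

We claim that $c_k\ne0$ for infinitely many odd $k$. If $b=0$, the last factor equals $\cc^{-k}(1-2^{k+1})\ne0$. If $b\ne0$, the numbers $\cc^2,\zeta^2,\bar\zeta^2$ are distinct. By the Vandermonde determinant, that factor then cannot vanish for three consecutive odd $k$.

The quotient of the two sides of \eqref{eq:products} has the form
\[
1=a\,m^{(r'-r)/2}e^{im\alpha'}\exp\Big(\sum_{k\le N,\ k\text{ odd}}c_kD_km^{-k}+O(m^{-N-1})\Big),
\]
where $a\ne0$, $\alpha'\in\R$ and $D_k:=\sum_j\xi_j^{-k}-\sum_j(\xi'_j)^{-k}$. Taking absolute values gives $r=r'$. Then $ae^{im\alpha'}\to1$, which forces $e^{i\alpha'}=1$ and $a=1$. By induction on $k$, all the products $c_kD_k$ vanish. Hence $D_k=0$ for infinitely many odd $k$.

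Remove from both tuples the entries they have in common. Suppose that some entries remain, and let $y$ be their least absolute value. By genericity, $y$ is attained either by one entry, or by one entry of each tuple with opposite signs. In both cases $|D_k|\ge(1-o(1))y^{-k}$ as $k\to\infty$ through odd values. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fock} and of the second part of Theorem~\ref{thm:special}]
By Lemma~\ref{lem:reduction}, it suffices to treat a special flow with $T$ ergodic and with period profile \eqref{eq:profile}. By Theorem~\ref{thm:criterion}, we may identify $L^2_0(X)$ with $L^2(\R,\sigma)$, where $\sigma$ is a probability measure and $U_t$ is multiplication by $e^{it\xi}$.

Fix $t\ne0$. Choose integers $k_n$ such that $k_nt+t_n$ is bounded, and pass to a subsequence along which it tends to a limit $c$. By Proposition~\ref{prop:limit}, $U_{-mt_n}$ converges weakly to $\int_0^1U_{mh(z)}\,dz$. Therefore, for each $m\ge1$,
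\begin{equation}\label{eq:weak}
e^{imk_nt\xi}\longrightarrow e^{imc\xi}p(m\xi)\quad\text{weakly in }L^2(\sigma).
\end{equation}
At an atom $\xi$ of $\sigma$, this forces $|p(\xi)|=1$, and hence $\xi=0$. Ergodicity excludes that case, so $\sigma$ has no atoms.

Let $\Xi$ be the disjoint union of the spaces $\{\xi_1<\dots<\xi_r\}\subset\R^r$, $r\ge1$. Equip the $r$-th space with the restriction of $\sigma^{\otimes r}$, which has mass $1/r!$. The operator $\bigoplus_rU_t^{\odot r}$ is unitarily equivalent to multiplication on $L^2(\Xi)$ by
\[
\chi(\xi_1,\dots,\xi_r):=e^{it(\xi_1+\dots+\xi_r)}.
\]
It suffices to show that $\chi$ is injective on a Borel set of full measure.

Products of functions of one variable span a dense subspace of $L^2(\sigma^{\otimes r})$. So \eqref{eq:weak} shows that $\chi^{mk_n}$ converges weakly in $L^2(\Xi)$ to
\[
p_m(\xi_1,\dots,\xi_r):=\prod_{j=1}^re^{imc\xi_j}p(m\xi_j).
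\]
The measurable functions of $\chi$ form a closed, hence weakly closed, subspace of $L^2(\Xi)$. Thus each $p_m$ agrees almost everywhere with a Borel function of $\chi$. Choose a Borel set $\Xi_0$ of full measure on which this holds for all $m$. Since $\sigma$ has no atoms, we may assume that all points of $\Xi_0$ are generic.

If two points of $\Xi_0$ have the same image under $\chi$, they satisfy \eqref{eq:products} for some $\alpha$. By Lemma~\ref{lem:gamma}, they coincide. This proves that the spectrum is simple. The sum $\xi_1+\dots+\xi_r$ is then also injective on $\Xi_0$, so the measures $\sigma^{*r}$ are carried by disjoint sets.
\end{proof}

\begin{remark}
By \eqref{eq:gamma}, $p$ has no real zeros. The Riemann--Lebesgue lemma and \eqref{eq:weak} then show that $\sigma$ has no absolutely continuous part. This recovers the singularity theorem of \cite{FKU} for these flows.
\end{remark}

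\section{Examples illustrating the roles of the assumptions}\label{sec:examples}

\begin{example}[Exceptional minimal flows]\label{ex:cover}
Let $(M,V)$ satisfy (A1)--(A2), and let $k\ge3$. The fundamental group of $M$ maps onto the free group on two generators, and hence onto the symmetric group $\mathfrak S_k$. Let $\widetilde M\to M$ be the corresponding connected normal covering. The lifted field again satisfies (A1)--(A2), and its flow commutes with the deck group $\mathfrak S_k$.

Every irreducible representation of $\mathfrak S_k$ occurs in $L^2(\widetilde M)$, including the standard one of dimension $k-1$. By Schur's lemma, the Koopman group on its isotypic component is a direct sum of $k-1$ equivalent groups. So the multiplicity is at least $k-1$ on part of the spectrum. Thus (A1)--(A2) alone do not imply simple spectrum.
\end{example}

\begin{example}[A single annulus]
Let $h(z)=-\log\sin\pi z$. Consider the flow
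\[
(z,y)\longmapsto\Big(z,\ y+\frac t{1+h(z)}\Big)\quad\text{on }(0,1)\times\R/\Z.
\]
It has exactly one shearless trajectory. For each $k\ge1$, the $k$-th angular Fourier mode has spectral type equivalent to Lebesgue measure on $(0,2\pi k)$. Hence the multiplicity is infinite.

Simple spectrum is therefore not inherited from the approximating annuli. In one fixed annulus, an observable can vanish near the shearless trajectory. Along a sequence of towers with $\ell_n\to0$, Lemma~\ref{lem:indep} makes this impossible.
\end{example}

\section{Further studies on Cartesian powers}\label{sec:powers}

The motion of $r$ particles in the same velocity field is described by the flow $\Phi_t\times\dots\times\Phi_t$ on $M^r$.

\begin{corollary}\label{cor:powers}
For almost every $V$ satisfying (A1)--(A2) and every $r\ge1$, the set of spectral multiplicities of this flow on $L_0^2(M^r)$ is
\[
\{r,\ r(r-1),\ r(r-1)(r-2),\ \dots,\ r!\}.
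\]
The same holds for each of its time-$t$ maps with $t\ne0$. In particular, the Cartesian square has homogeneous spectrum of multiplicity two.
\end{corollary}

\begin{proof}
The space $L^2_0(M^r)$ is the direct sum, over $1\le k\le r$, of $\binom rk$ copies of $L_0^2(M)^{\otimes k}\cong L^2(\sigma^{\otimes k})$. Since $\sigma$ has no atoms, splitting $\R^k$ according to the order of the coordinates identifies this space with $k!$ copies of $L_0^2(M)^{\odot k}$. By Theorem~\ref{thm:fock}, these symmetric powers have simple and mutually singular spectra. So the multiplicities are the numbers $\binom rkk!$.
\end{proof}

\section{Conclusions and perspectives}\label{sec:conclusion}

\subsection{Conclusions}

Both main theorems come from the period profile \eqref{eq:profile}, but they use different information about it. Theorem~\ref{thm:simple} needs only its shape: the shear vanishes at one trajectory and grows away from it. Theorem~\ref{thm:fock} uses the exact formula, through the Gamma quotient \eqref{eq:gamma}. Combined with \cite{U09,FKU}, Theorem~\ref{thm:simple} says that a typical minimal flow with nondegenerate saddles has simple, purely singular continuous spectrum on $L^2_0(M)$.

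\subsection{Perspectives}

The following cases lie outside our argument.
\begin{itemize}
\item[(i)] \textit{Profiles without a critical point.} If $\cc=0$ and $b\ne0$, as for von Neumann flows, the profile is affine. The filter of Lemma~\ref{lem:filter} then singles out no trajectory.
\item[(ii)] \textit{Special interval exchanges.} Self-similar interval exchanges need not have towers satisfying (T1). It would be interesting to know whether the multiplicity of the corresponding flows is bounded in terms of the genus.
\end{itemize}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:towers}}\label{app:towers}

We recall the facts about Rauzy--Veech induction that we use. The norm of a nonnegative matrix is the sum of its entries.

\begin{itemize}
\item[(R1)] (See \cite{V82}.) For almost every $\lambda$, the induction produces a path in a finite graph and a decreasing sequence of intervals starting with $[0,1)$. The first return map to each interval exchanges $d$ subintervals. The towers over these subintervals, with the return times as heights, partition $[0,1)$, and later partitions refine earlier ones.

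The part of the path between two stages determines an invertible nonnegative integer matrix $B$, multiplicatively under concatenation. The entry $B_{ab}$ counts the passages of the later tower $b$ through the earlier tower $a$. The lengths and heights satisfy $\lambda^{\rm old}=B\lambda^{\rm new}$ and $q^{\rm new}=B^\top q^{\rm old}$. The length vectors following a given path form the cone $B\R_+^d$.

\item[(R2)] (See \cite{V82,Zo}.) There is a path $\gamma_*$, of some length $s$, whose matrix $E$ has positive entries. Let $\Delta_*$ be the set of normalized interval exchanges whose path begins with $\gamma_*$. Almost every orbit of the normalized induction visits $\Delta_*$ infinitely often. The first return map to $\Delta_*$ preserves an ergodic probability measure equivalent to Lebesgue measure, and the logarithm of the norm of the return matrix is integrable.
\end{itemize}

Let $\rho_1<\rho_2<\cdots$ be the times of the visits to $\Delta_*$. We call the initial stage \emph{level} $0$, and stage $\rho_{ms}+s$ \emph{level} $m$ for $m\ge1$. At level $m$, denote the lengths by $\lambda^{(m)}_a$, their sum by $L_m$, and the heights by $q_a^{(m)}$. Let $A_m$ be the matrix from level $m$ to level $m+1$.

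The path between two consecutive levels ends with $\gamma_*$. Hence $A_m$ has positive entries and $(A_m)_{ab}\le\nu(A_m)_{ab'}$ for all $a,b,b'$, where $\nu:=\max E_{ab}/\min E_{ab}$. Since $\sum_aq_a^{(m)}\lambda_a^{(m)}=1$, it follows that
\begin{equation}\label{eq:balance}
\begin{gathered}
q_a^{(m)}\le\nu q_b^{(m)},\qquad\nu^{-1}\le q_a^{(m)}L_m\le\nu,\\
\lambda_a^{(m)}\ge L_{m+1},\qquad2L_{m+1}\le L_m\le\|A_m\|L_{m+1}.
\end{gathered}
\end{equation}
Set $\vartheta:=\max\{1/2,1-\nu^{-2}\}$, and fix $\varepsilon>0$ with $e^{4\varepsilon}\vartheta<1$.

\medskip\noindent\textit{Step 1. Levels with a controlled past.}
Let $Y_i$ be the logarithm of the norm of the matrix from time $\rho_i$ to time $\rho_{i+1}$. By (R2) and the ergodic theorem, there is $\Lambda_0>0$ such that, almost surely, the averages of $(Y_i-\Lambda_0)_+$ tend to a limit less than $\varepsilon/s$. For $m\ge1$, we have
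\[
\log\|A_m\|\le\log\|E\|+\sum_{ms\le i<(m+1)s}Y_i.
\]
Put $\Lambda:=s\Lambda_0+\log\|E\|$. Then, almost surely,
\[
W_m:=\sum_{k<m}\big((\log\|A_k\|-\Lambda)_+-\varepsilon\big)\longrightarrow-\infty.
\]
Call $m\ge1$ \emph{good} if $W_m\le W_k$ for all $k<m$. Almost surely there are infinitely many good levels. If $m$ is good, then
\begin{equation}\label{eq:good}
\|A_{m-i}\|\le e^{\Lambda+\varepsilon i},\qquad L_{m-i}/L_m\le e^{(\Lambda+\varepsilon)i},\qquad1\le i\le m.
\end{equation}

\medskip\noindent\textit{Step 2. Good levels with one dominant tower.}
Choose $\lambda$ uniformly in the simplex. Let $\mathcal F_m$ be the $\sigma$-algebra generated by the path up to level $m$. The time of level $m$ is a stopping time, and the event that $m$ is good belongs to $\mathcal F_m$.

The projective action of $B$ on the simplex has Jacobian proportional to $\|B\lambda'\|^{-d}$. Hence, given $\mathcal F_m$, the vector $\lambda'=\lambda^{(m)}/L_m$ has density proportional to $(\sum_aq_a^{(m)}\lambda'_a)^{-d}$. By \eqref{eq:balance}, this density is at least $\nu^{-d}$ times the uniform one. So, for each $\delta\in(0,1/2)$, the event
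\begin{equation}\label{eq:dominant}
\lambda_1^{(m)}>(1-\delta)L_m
\end{equation}
has conditional probability at least some $c_\delta>0$.

Let $D_N$ be the event that some good $m\ge N$ satisfies \eqref{eq:dominant}. Then $\mathbb P(D_N\mid\mathcal F_m)\ge c_\delta$ at every good $m\ge N$. The infinite path determines $\lambda$, because the positive matrix $E$ occurs in it infinitely often. By L\'evy's zero--one law, $\mathbb P(D_N\mid\mathcal F_m)\to\mathbf 1_{D_N}$ almost surely. Hence $\mathbb P(D_N)=1$.

Thus, almost surely, there are good levels $m_n\to\infty$ satisfying \eqref{eq:dominant} with $\delta=1/(n+2)$. We take the first tower of level $m_n$, so that $\ell_n=\lambda_1^{(m_n)}$ and $q_n=q_1^{(m_n)}$. In what follows, we write $m=m_n$.

The map $T^{q_n}$ translates $J_n$ within the interval of level $m$. Therefore $|\delta_n|\le L_m-\ell_n=o(\ell_n)$. By \eqref{eq:balance}, an arc of length $\ell_n$ meets at most three floors of level $m-1$. So it meets at most $3\|A_{m-1}\|\le C$ floors of level $m$. Those outside $\cT_n$ have length $o(\ell_n)$. This proves (ii). It also gives $q_n\ell_n\to1$, and hence (T1).

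\medskip\noindent\textit{Step 3. Discrepancy for one floor.}
The matrix $P_k$ with entries $q_a^{(k)}(A_k)_{ab}/q_b^{(k+1)}$ has column sums equal to one. Each column is entrywise at least $\nu^{-2}$ times any other. Thus $P_k$ contracts vectors with zero sum by the factor $\vartheta$ in $\ell^1$.

Let $k\le l$ and $B:=A_k\cdots A_{l-1}$. The product $P_k\cdots P_{l-1}$ has entries $q_a^{(k)}B_{ab}/q_b^{(l)}$. Its columns are within $2\vartheta^{l-k}$ of each other in $\ell^1$. The vector $(q_a^{(k)}\lambda_a^{(k)})_a$ is a convex combination of these columns, with weights $q_b^{(l)}\lambda_b^{(l)}$. For $k\le l\le m$, we conclude from \eqref{eq:balance} that
\begin{equation}\label{eq:passage}
\big|B_{ab}-q_b^{(l)}\lambda_a^{(k)}\big|\le C\vartheta^{l-k}\frac{L_k}{L_l}\le C\vartheta^{m-k}\frac{L_k}{L_m}.
\end{equation}

Fix $x\in J_n$ and $j\le q_n$. For a set $K$, write
\[
D(K):=\#\{0\le j'<j:T^{j'}x\in K\}-j|K|.
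\]
Let $P$ be a floor of level $k=m-i$. Split the orbit segment greedily into complete passages through towers of levels $m,m-1,\dots,k$. There is at most one passage of level $m$, and there are at most $\|A_l\|$ passages of level $l<m$. What remains is part of one passage of level $k$.

The contribution of each complete passage to $|D(P)|$ is bounded by \eqref{eq:passage}. The remainder visits $P$ at most once and has length at most $\nu/L_k$, so it contributes $O(1)$. Since $\vartheta^iL_k/L_m\ge1$, \eqref{eq:good} gives
\begin{equation}\label{eq:floor}
|D(P)|\le C(i+1)e^{\varepsilon i}\vartheta^i\,L_k/L_m.
\end{equation}

\medskip\noindent\textit{Step 4. Discrepancy for an arc.}
An arc is a union of at most two intervals, so let $K$ be an interval. Decompose $K$ into the maximal floors of levels at most $m$ that it contains, and at most two further pieces, each inside a floor of level $m$. The number of maximal floors of level $k=m-i$ is at most $2\|A_{k-1}\|$ if $k\ge1$, and at most $d$ if $k=0$. In both cases it is at most $Ce^{\varepsilon i}$. The floors of level $m$ and the two further pieces contribute $O(1)$ to $D(K)$.

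Set $\gamma:=\varepsilon/(\Lambda+\varepsilon)$. If $K$ contains a floor of level $k=m-i<m$, then $L_{k+1}\le|K|$ by \eqref{eq:balance}. Using \eqref{eq:good}, we get
\[
\frac{L_k}{L_m}\le Ce^{\varepsilon i}\frac{L_{k+1}}{L_m}\le Ce^{\varepsilon i}\Big(\frac{|K|}{L_m}\Big)^{1-\gamma}e^{\gamma(\Lambda+\varepsilon)i}=Ce^{2\varepsilon i}\Big(\frac{|K|}{L_m}\Big)^{1-\gamma}.
\]
Summing \eqref{eq:floor} over the maximal floors yields
\[
|D(K)|\le C+C\Big(\frac{|K|}{L_m}\Big)^{1-\gamma}\sum_{i\ge1}(i+1)(e^{4\varepsilon}\vartheta)^i.
\]
The series converges and $\ell_n\le L_m$. This proves (i). \qed

\subsection{Reduction to special flows}

The following representation is standard; see \cite{CF,U11,FKU}. We recall the computation of the roof, since we use the absolute continuity of its regular part.

\begin{lemma}\label{lem:reduction}
Under (A1)--(A2), the flow is isomorphic, after normalizing the measures, to a special flow over an interval exchange $T_{\pi,\lambda}$ with $\pi$ irreducible, under a roof satisfying (B). If a property holds for every irreducible $\pi$ and almost every $\lambda$, then it holds for the interval exchange associated with almost every $V$.
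\end{lemma}

\begin{proof}
Take a transversal segment with endpoints suitably placed on separatrices, and parametrize it by $\int\eta$. By the references above, the first return map is an exchange of $d=4g-3$ intervals with irreducible permutation. Their lengths are the integrals of $\eta$ over a basis of $H_1(M,\Sigma;\Z)$, and the flow is the special flow under the first return time $f$. There are only countably many bases and permutations. Hence a null set of lengths corresponds to a null set of vectors of integrals, which gives the second assertion.

The function $f$ is bounded below by a positive constant, and it is smooth inside the exchanged intervals. Its singularities come from passages near saddles. Near a saddle, the Morse lemma gives coordinates with $\eta=d(xy)$ and area density $\mu(x,y)>0$. The time spent in $[0,\varrho]^2$ by the trajectory $xy=u>0$ is
\[
\tau(u)=\int_{\sqrt u}^\varrho\mu(x,u/x)\frac{dx}x+\int_{\sqrt u}^\varrho\mu(u/y,y)\frac{dy}y.
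\]
Differentiation gives $\tau'(u)=-\mu(0,0)/u+O(u^{-1/2})$. Thus $\tau(u)+\mu(0,0)\log u$ is absolutely continuous up to $u=0$.

The same formula holds in the other three sectors. Two of the four sectors are entered from the left of an incoming separatrix, and two from the right. So each saddle contributes $2\mu(0,0)$ to each of the sums $\sum_aC_a^+$ and $\sum_aC_a^-$. This proves (B).
\end{proof}

\end{document}
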